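\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Bbar}{\overline{B}}
\newcommand{\Obar}{\overline{O}}
\newcommand{\pbar}{\overline{p}}
\newcommand{\cleq}{\preccurlyeq}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Trapped rays and stability]{Trapped rays and a geometric criterion for the stable recovery of a wave speed}
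\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the recovery of a smooth wave speed from waves generated and recorded outside the unknown region during a finite time. We show that stability is governed by a reflection condition: every infinitesimal mirror must reflect some ray arriving from outside into a ray which returns there. This is much weaker than the absence of trapped rays. If the condition fails for a speed, no H\"older estimate holds near it, whatever the exponent, even if all sources are used. If it holds then, apart from a nowhere dense set of speeds, finitely many directional point sources give H\"older stability with any exponent below one. Caustics and open sets of trapped rays are allowed.
\end{abstract}

\maketitle

\section{Introduction and main results}

In what follows $d\ge2$, $B$ is the open unit ball of $\R^d$, $S$ is the set of unit vectors, $O=\{2<|x|<3\}$ and $O_T=O\times(0,T)$. We write $\Cc$ for the set of smooth positive functions on $\R^d$ which equal $1$ outside $B$, with the $C^\infty$ topology.

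For a wave speed $c\in\Cc$ let $\Lc_c=c^{-2}\pa_t^2-\Delta$. For a source $F\in L^2(O_T)$, extended by zero, let $u$ solve
\begin{equation}\label{eq:ivp}
\Lc_cu=F\quad\text{in }\R^d\times\R,\qquad u=0\quad\text{for }t<0.
\end{equation}
The forward map is
\[
c\mapsto\Lambda_c,\qquad \Lambda_c:L^2(O_T)\to L^2(O_T),\qquad \Lambda_cF=u|_{O_T}.
\]
We ask for which speeds this map has a H\"older continuous inverse, and whether finitely many sources are then enough.

Fix a radius $r_0>0$, as small as one likes. A \emph{(directional) point source} at $z_0\in O_1$ is a real $F\in L^2$, compactly supported in $O_1\cap\{|z-z_0|<r_0\}$, whose Fourier transform is $e^{-iz_0\cdot\zeta}q(\zeta)$ for a classical symbol $q$. Thus $F$ is smooth away from $z_0$ and $q$ is its radiation pattern; a rapidly decreasing $q$ is permitted. If $u,\acute u$ solve \eqref{eq:ivp} for the speeds $c,\acute c$, then $u-\acute u$ is a free wave outside $B$. By the $L^2$ estimate for the Dirichlet problem \cite{LLT},
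\[
\|(\Lambda_c-\Lambda_{\acute c})F\|_{L^2(O_T)}\le C_T\|u-\acute u\|_{L^2(\pa B\times(0,T))}.
\]
So each source contributes one function of $d$ variables, and the problem with finitely many sources is formally determined.

Our starting point is the work of Krishnan, Rakesh and Senapati \cite{KRS}. They proved Lipschitz stability for the time dependent lower order coefficients of a wave operator with constant speed, using point sources at finitely many locations and ideas from \cite{BK,RS}. Their approach has been extended to Lorentzian metrics by Oksanen, Rakesh and Salo \cite{ORS}, and to potentials on curved backgrounds by Filippas and Oksanen \cite{FO}. These results need fronts without caustics, and unknowns with compact support in time.

For a time independent speed, the full data give uniqueness in any geometry \cite{Bel}, and double logarithmic estimates hold in great generality \cite{BKL}. H\"older estimates were proved for simple metrics in \cite{SU05,BD,Mon}. The articles \cite{BZ,SUV} treat certain caustics and convex foliations. They use the energy norm for the data, in which closeness forces equality of the lens data; in the norm used here the forward map is continuous. With trapped rays, the geometric control condition of \cite{BLR} fails, and with it the observability estimate on which many stability proofs rest. We show that the inverse problem is governed by a different and much weaker condition.

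We need some definitions. The \emph{rays} are the unit speed geodesics of $c^{-2}dx^2$. For $\theta\in S$, let $\gamma_{x,\theta}$ be the ray which leaves $x$ at time $0$ in the direction $\theta$, and let $\theta(t)\in S$ be its direction at time $t$. For $x\in\Bbar$, we say $\theta$ \emph{escapes} from $x$ if $\gamma_{x,\theta}(t)\notin\Bbar$ for some $t>0$. This is an open condition in $(c,x,\theta)$, and a ray which has left $\Bbar$ never returns.

\begin{defn}
Let $x\in\Bbar$ and $\xi\in S$. A \textbf{reflecting pair} for $(x,\xi)$ is a pair of directions $\theta_1,\theta_2$, both escaping from $x$, such that $\theta_1+\theta_2$ is a non-zero multiple of $\xi$. A \textbf{meeting time} of the pair is a $t\in\R$ with $\gamma_{x,\theta_1}(-t)=\gamma_{x,\theta_2}(t)\in\Bbar$. The pair is \textbf{dominant} if
\begin{equation}\label{eq:dom}
|\theta_1(-t)+\theta_2(t)|<|\theta_1+\theta_2|\qquad\text{for every meeting time }t\neq0.
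\end{equation}
A speed satisfies the \textbf{reflection condition} if every $(x,\xi)\in\Bbar\times S$ has a reflecting pair. We write $\Rc$ for the set of these speeds, and $\Dc\subset\Rc$ for the set of speeds for which every $(x,\xi)$ has a dominant pair.
\end{defn}

A mirror at $x$ with normal $\xi$ reflects the incident ray $t\mapsto\gamma_{x,\theta_1}(-t)$ into the ray $\gamma_{x,\theta_2}$. The directions are related by $\theta_2=\theta_1^*$, where
\[
\theta^*:=2(\theta\cdot\xi)\xi-\theta .
\]

Our first result is stability for the formally determined problem. The competing speed $\acute c$ is subject to no geometric condition and need not be close to $c$.

\begin{theorem}[Stability]\label{thm:stab}
Suppose $c_0\in\Dc$. There is an integer $N>0$ with the following property. Given an integer $k>N+2d$ and $A>0$, there are $T,C>0$, point sources $F_1,\dots,F_J$ and a neighborhood $\Uc$ of $c_0$ such that
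\[
\|c^{-2}-\acute c^{-2}\|_{H^{-N}}\le C\Ec,\qquad \|c-\acute c\|_{L^2}\le C\Ec^{k/(k+N)},\qquad
\Ec:=\sum_{j=1}^J\|(\Lambda_c-\Lambda_{\acute c})F_j\|_{L^2(O_T)},
\]
for all $c\in\Uc$ and all $\acute c\in\Cc$ with $\|\log\acute c\|_{C^k}\le A$.
\end{theorem}

The next result shows that the extra requirement \eqref{eq:dom} costs very little. We call $c$ non-trapping if every direction escapes from every point of $\Bbar$.

\begin{theorem}[Dominant pairs]\label{thm:gen}
The sets $\Dc$ and $\Rc$ are open, $\Dc$ contains every non-trapping speed, and $\Dc$ is dense in $\Rc$.
\end{theorem}

The reflection condition is also necessary, with no exceptional set.

\begin{theorem}[Instability]\label{thm:inst}
Suppose $c_0\in\Cc\setminus\Rc$. For all $T,\alpha,C>0$, every neighborhood of $c_0$ contains speeds $c,\acute c$ with
\[
\|c-\acute c\|_{L^2}>C\,\|\Lambda_c-\Lambda_{\acute c}\|^\alpha_{L^2(O_T)\to L^2(O_T)}.
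\]
\end{theorem}

By Theorem \ref{thm:gen}, the set $\Rc\setminus\Dc$ is nowhere dense. The three theorems therefore give the following criterion.

\begin{corollary}\label{cor:main}
For all $c_0$ in an open dense subset of $\Cc$, the following are equivalent.
\begin{enumerate}
\item[(a)] The speed $c_0$ satisfies the reflection condition.
\item[(b)] For some $T,\alpha,C>0$, we have $\|c-\acute c\|_{L^2}\le C\|\Lambda_c-\Lambda_{\acute c}\|^\alpha$ for all $c,\acute c$ near $c_0$.
\item[(c)] For every $\alpha\in(0,1)$ there are $T,C$ and finitely many point sources such that $\|c-\acute c\|_{L^2}\le C\Ec^\alpha$ for all $c,\acute c$ near $c_0$.
\end{enumerate}
\end{corollary}

We add some remarks on the scope of these results.
\begin{itemize}
\item The reflection condition holds if more than half of the directions escape from each point. For a radial speed it is equivalent to
\begin{equation}\label{eq:herg}
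\frac{r}{c(r)}<\sqrt2\,\frac{r'}{c(r')}\qquad\text{for all }0<r<r',
\end{equation}
which is the Herglotz monotonicity condition relaxed by the factor $\sqrt2$. There are speeds in $\Dc$ with an open set of trapped rays. See Section \ref{sec:ex}.
\item We do not know whether stability holds on $\Rc\setminus\Dc$.
\item The sources, their number and the constants depend on $c_0$ and the a priori bound, and are obtained by compactness. We do not treat finitely many isotropic sources $\delta(z-z_0)$.
\end{itemize}

That a singularity is imaged by a pair of rays which reflect from it is a basic principle of linearized seismic inversion, going back to Beylkin \cite{Bey} and Rakesh \cite{Rak}. A second meeting of the two rays produces an artifact \cite{NS}. Such meetings are excluded by hypothesis in \cite{KSV}, and are studied for generic speeds by Stolk \cite{Sto}. We allow them: by \eqref{eq:dom} an artifact comes from a lower frequency of the unknown than the true reflection does, so it is small in a sufficiently negative Sobolev norm. The passage from a linear estimate with loss to a nonlinear one is in the spirit of \cite{SU09}. For instability caused by microlocal smoothing see \cite{KRuS}. To exclude every exponent in Theorem \ref{thm:inst}, we must also control multiple scattering of all orders, and frequencies at which the Born series is not useful.

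From now on $p=c^{-2}$, $\acute p=\acute c^{-2}$ and $\pbar=\acute p-p$. We write $\|\cdot\|_s$ for the $H^s(\R^d)$ norm and $\cleq$ for an inequality up to a constant. For a smooth $m$ supported in $\Bbar$, and $u$ as in \eqref{eq:ivp}, the linearized wave $w_c(m,F)$ is the solution of
\[
\Lc_cw=-m\,u_{tt},\qquad w=0\quad\text{for }t<0.
\]
If $G\in C_c^\infty(O\times\R)$, and $v$ solves $\Lc_cv=G$ with $v=0$ for large $t$, then
\begin{equation}\label{eq:pair}
\la w_c(m,F),G\ra=\iint m\,u_tv_t\,dx\,dt .
\end{equation}
Theorem \ref{thm:stab} rests on the following estimate, proved in Section \ref{sec:prop}.

\begin{proposition}\label{prop:key}
Suppose $c_0\in\Dc$. There are $N,T,C$, point sources $F_1,\dots,F_J$ and a neighborhood $\Uc$ of $c_0$ such that
\[
\|m\|_{-N}\le C\Big(\sum_{j=1}^J\|w_c(m,F_j)\|_{H^{-1}(O_T)}+\|m\|_{-N-1}\Big)
\]
for all $c\in\Uc$ and all real smooth $m$ supported in $\Bbar$.
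\end{proposition}

We use the standard calculus of Fourier integral operators \cite{DH,Hor}, and the semiclassical elliptic and propagation estimates of \cite[Appendix E]{DZ}.

\section{Proof of Theorem \ref{thm:stab}}

We remove the last term in Proposition \ref{prop:key} by compactness. The injectivity this requires comes from the classical low frequency reduction to Calder\'on's argument \cite{Cal}. For $\sigma>0$ let $R_\sigma=(-\Delta+\sigma^2p)^{-1}$ and $\acute R_\sigma=(-\Delta+\sigma^2\acute p)^{-1}$.

\begin{lemma}\label{lem:cal}
Let $p,\acute p$ be continuous, positive and equal to $1$ outside $B$. Let $m$ be a distribution supported in $\Bbar$. Assume that $m$ is a bounded function or that $p,\acute p$ are smooth. If
\[
\la m,(\acute R_\sigma f)(R_\sigma g)\ra=0\qquad\text{for all }f,g\in C_c^\infty(O),\ \sigma>0,
\]
then $m=0$.
\end{lemma}

\begin{proof}
Let $H$ be harmonic on $\R^d$, and let $H_\sigma$ solve $(-\Delta+\sigma^2p)H_\sigma=0$ in $3B$ with the boundary values of $H$. Take $\chi\in C_c^\infty(3B)$ equal to $1$ near $2\Bbar$. Then $\chi H_\sigma=R_\sigma g$ with $g=[-\Delta,\chi]H_\sigma\in C_c^\infty(O)$. As $\sigma\to0$ we have $H_\sigma\to H$ in $L^2(3B)$, and in $C^\infty(3B)$ if $p$ is smooth.The same holds for $\acute p$, so $m$ annihilates all products of two harmonic functions. The functions $e^{(i\xi\pm\eta)\cdot x}$, with $\eta\perp\xi$ and $|\eta|=|\xi|$, show that $\widehat m=0$.
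\end{proof}

We next estimate the linearization error. We have $\Lc_c(\acute u-u)=-\pa_t(\pbar\,\acute u_t)$. The energy estimate for the time integral of $\acute u-u$ gives
\begin{equation}\label{eq:lip}
\|\acute u-u\|_{L^2(\R^d\times(0,T))}\cleq\|\pbar\|_{L^\infty}\|F\|_{L^2}.
\end{equation}
For $G\in C_c^\infty(O_T)$ and $v$ as in \eqref{eq:pair},
\[
\la\acute u-u-w_c(\pbar,F),G\ra=-\iint\pbar\,(\acute u-u)\,v_{tt},
\]
and the $L^2$ norm of $v_{tt}$ over $0<t<T$ is $\cleq\|G\|_{H^1}$. Hence, for fixed $F$ and $T$,
\begin{equation}\label{eq:quad}
\|\acute u-u-w_c(\pbar,F)\|_{H^{-1}(O_T)}\cleq\|\pbar\|_{L^\infty}^2\cleq\|\pbar\|_d^2\le\|\pbar\|_{-N}\|\pbar\|_{N+2d}.
\end{equation}

Take $N$ and the sources from Proposition \ref{prop:key}. Extend these to a sequence of point sources $F_j$ whose span is dense in $L^2(O_1)$. If the first estimate of the theorem were false, there would be $c_l\to c_0$ in $\Cc$, and $\acute c_l$ obeying the a priori bound, such that
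\begin{equation}\label{eq:contra}
\sum_{j\le l}\|(\Lambda_{c_l}-\Lambda_{\acute c_l})F_j\|_{L^2(O_l)}<\frac1l\,\|\pbar_l\|_{-N}.
\end{equation}

Along a subsequence, $\acute c_l$ converges in $C^{k-1}$ to a positive function $\acute c$. By \eqref{eq:lip} and \eqref{eq:contra}, the waves generated by each $F_j$ for $c_0$ and $\acute c$ agree on $O\times\R$. The functions
\[
f_{j,\sigma}=\int e^{-\sigma t}F_j\,dt
\]
span a dense subspace of $L^2(O)$. Taking Laplace transforms, we get $R_\sigma f=\acute R_\sigma f$ on $O$ for all $f\in L^2(O)$, where $R_\sigma$ corresponds to $c_0$. The resolvent identity and Lemma \ref{lem:cal} give $\acute c=c_0$. Thus $\|\pbar_l\|_{N+2d}\to0$.

Put $m_l=\pbar_l/\|\pbar_l\|_{-N}$. By \eqref{eq:quad} and \eqref{eq:contra},
\begin{equation}\label{eq:wzero}
w_{c_l}(m_l,F_j)\to0\quad\text{in }H^{-1}(O_T),\qquad\text{for every }j\text{ and }T.
\end{equation}
Along a further subsequence $m_l\to m$ in $H^{-N-1}$, and Proposition \ref{prop:key} shows that $m\ne0$.

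Fix $g\in C_c^\infty(O)$ and a non-zero $\rho\in C_c^\infty(0,1)$ with $\rho\geq0$. Let $U_l,Y_l$ solve \eqref{eq:ivp} for the speed $c_l$ and the sources $\rho*_tF_j$ and $\rho(t)g(x)$. All their time derivatives obey energy estimates. By elliptic regularity they therefore converge in $C^\infty(2B\times\R)$ to the corresponding solutions $U,Y$ for $c_0$, and every local $C^r$ norm of $U$ and $Y$ grows at most polynomially in $t$.

Apply \eqref{eq:pair} with $v=Y_l(\cdot,s-t)$. Using \eqref{eq:wzero} and invariance under time translations, we obtain
\[
\int\la m,U_t(\cdot,t)\,Y_t(\cdot,s-t)\ra\,dt=0,\qquad s\in\R.
\]
The Laplace transform in $s$ gives $\la m,(R_\sigma f_{j,\sigma})(R_\sigma g)\ra=0$. Since $R_\sigma:L^2(O)\to C^\infty(2B)$ is continuous, Lemma \ref{lem:cal} gives $m=0$, a contradiction.

This proves the first estimate. The second follows by interpolation between $H^{-N}$ and $H^k$, after shrinking $\Uc$ so that $\log c$ is bounded in $C^k$ on it. \qed

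\section{Proof of Theorem \ref{thm:gen}}\label{sec:gen}

Consider a reflecting pair, and vary $c,x,\theta_1,\theta_2$ slightly. The directions still escape, with bounded exit times, so the meeting times remain bounded. The non-zero meeting times stay away from $0$, because $\gamma_{x,\theta_2}(t)-\gamma_{x,\theta_1}(-t)$ has the derivative $c(x)(\theta_1+\theta_2)\ne0$ at $t=0$. A limit of meeting times is a meeting time, so \eqref{eq:dom} persists if it held initially. A small rotation adapts the pair to a nearby $\xi$. By the compactness of $\Bbar\times S$, the sets $\Rc$ and $\Dc$ are open.

If $\theta=\xi$ or $\theta=-\xi$ escapes from $x$, then $(\theta,\theta)$ is a dominant pair for $(x,\xi)$. Indeed, if \eqref{eq:dom} failed at a meeting time $t\neq0$, then $\theta(-t)=\theta(t)$ and the ray would be periodic. So non-trapping speeds belong to $\Dc$. The same remark gives a dominant pair for any speed when $x\in\pa B$.

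The density is a transversality argument of the type used for bumpy metrics and in \cite{Sto}. We need two lemmas.

\begin{lemma}\label{lem:end}
Suppose a ray segment passes exactly once through a point $y\in B$, which is not one of its end points. Keep its initial point, initial direction and length fixed. Then the derivative of the final point and direction with respect to $c$ is surjective, even on perturbations supported in an arbitrarily small neighborhood of $y$.
\end{lemma}

\begin{proof}
Rays are projections of the orbits of $H=c(x)|\eta|$ on $\{H=1\}$. Perturb $H$ by $\psi H$, with $\psi(x)$ supported near $y$. Let $X$ be a solution of the linearized Hamilton equations along the orbit, and let $Y$ be its $x$ component. The quantities $dH(X)$ and $\eta\cdot Y$ are constant along the orbit.

Up to a sign, the symplectic product of $X$ with the variation of the end point is
\[
\int\big(d\psi(Y)+\psi\,dH(X)\big)\,dt=\int\big(d\psi(Y^\perp)+\psi\,dH(X)\big)\,dt,
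\]
where $Y^\perp$ is the part of $Y$ normal to the ray. If this vanishes for all $\psi$, then $dH(X)=0$ and $Y^\perp=0$ on an interval. Hence $X$ is a constant multiple of the Hamilton field. So the variations span the symplectic complement of that field, which is the tangent space of $\{H=1\}$.
\end{proof}

\begin{lemma}\label{lem:sard}
Let $X,Y$ be manifolds, let $\Phi:\Cc\times X\to Y$ be smooth, and let $Z\subset Y$ be a submanifold of codimension greater than $\dim X$. For $c$ outside a meagre set, there is no $x\in X$ such that $\Phi(c,x)\in Z$ and $d\Phi(c,x)$ is onto.
\end{lemma}

\begin{proof}
Let $(c,x)$ be such a point. Choose a finite dimensional space $V$ of perturbations, a neighborhood $\Uc$ of $c$ and a compact neighborhood $X'$ of $x$, so that $(v,x')\mapsto\Phi(c'+v,x')$ is a submersion for $c'\in\Uc$, $x'\in X'$ and small $v\in V$. The preimage of $Z$ under this map has dimension less than $\dim V$, so its projection to $V$ has measure zero.

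If $Z'$ is a compact neighborhood of $\Phi(c,x)$ in $Z$, it follows that the relatively closed set $\{c'\in\Uc:\Phi(c',X')\cap Z'\neq\emptyset\}$ is nowhere dense. Since $\Cc\times X$ is second countable, countably many such sets suffice.
\end{proof}

Fix a countable dense set $S_0\subset S$. For $\theta^1,\dots,\theta^{2d}\in S_0$, define
\[
\Phi(c;x,\xi,t_1,\dots,t_{2d})=\big(\gamma_{x,\theta^j}(-t_j)-\gamma_{x,\theta^{j*}}(t_j)\big)_{j=1}^{2d}\in\R^{2d^2},\qquad x\in B,\ \xi\in S.
\]
Since $4d-1<2d^2$, Lemma \ref{lem:sard} gives a residual set of $c$ for which none of these countably many maps has a zero at which $d\Phi$ is onto. It is enough to show that every $c\in\Rc$ in this residual set belongs to $\Dc$.

Suppose not. Then some $(x,\xi)$ with $x\in B$ has no dominant pair. So there is a non-empty open set $\Theta\subset S$ such that, for each $\theta\in\Theta$, the pair $(\theta,\theta^*)$ is reflecting and has a non-zero meeting time. Let $t(\theta)$ be such a time of least modulus. After shrinking $\Theta$ we have $|t(\theta)|\le L$ for some $L$. We call the segments $\gamma_{x,\theta}(-t)$ and $\gamma_{x,\theta^*}(t)$, for $t$ between $0$ and $t(\theta)$, the \emph{legs} of $\theta$. Their interiors lie in $B$.

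One of the legs has an arc which does not overlap the other leg. Otherwise, since the rays are not periodic, the legs would correspond to the same parameter interval of one ray. They would traverse it in opposite senses, as $\theta^*\neq-\theta$, and then $t(\theta)/2$ would be a meeting time.

Now choose $\theta^1,\dots,\theta^{2d}\in\Theta\cap S_0$ successively. We require that none of $\pm\theta^j,\pm\theta^{j*}$ is a direction in which $\gamma_{x,\theta^i}$ or $\gamma_{x,\theta^{i*}}$, with $i<j$, passes through $x$ during $|t|\le2L$. This excludes finitely many values at each step, and it ensures that legs with different indices do not overlap.

Segments which do not overlap have only finitely many crossings. So for each $j$ there is a point of $B$ which is passed exactly once by one leg of $\theta^j$, and by no other leg. By Lemma \ref{lem:end}, $d\Phi$ is onto at the zero given by $t_j=t(\theta^j)$. This contradiction proves the theorem. \qed

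The same two lemmas give a fact needed in the next section.

\begin{lemma}\label{lem:loop}
Fix $x_0\in B$ and $\xi\in S$. For a dense set of $c$, there are no $\theta\in S$, $t>0$ and $r\in\mathbb Q$ with $\gamma_{x_0,\theta}(t)=x_0$ and $\theta(t)\cdot\xi=r\,\theta\cdot\xi$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:sard} to $\Phi(c;\theta,t)=(\theta,\gamma_{x_0,\theta}(t),\theta(t))$. The variables $(\theta,t)$ have dimension $d$, and the excluded values form a countable union of submanifolds of codimension at least $d+1$. By Lemma \ref{lem:end}, for a residual set of $c$ there is no loop of the stated kind which passes some point exactly once.

Taking $r=1$ and one minimal period, we see that no periodic ray passes through $x_0$. But then every loop at $x_0$ passes some point exactly once.
\end{proof}

\section{Proof of Theorem \ref{thm:inst}}\label{sec:inst}

We add to the medium a weak, finely layered patch whose normal has no reflecting pair. The data do depend on the amplitude of the layers, through quadratic and higher terms. We show that they do not depend on the phase of the layers, to any prescribed order.

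Let $(x_0,\xi)$ have no reflecting pair for $c_0$. We saw in Section \ref{sec:gen} that $x_0\in B$. There is no $\theta$ for which both $\theta$ and $\theta^*$ escape from $x_0$. For $\theta\cdot\xi\neq0$ this is the hypothesis, and for $\theta\cdot\xi=0$ it follows since escaping is an open condition. For a speed $c$ define the compact set
\[
E=\{\theta\in S:|\gamma_{x_0,\theta}(T+1)|\ge2\}.
\]
By compactness, for all $c$ near $c_0$ we have
\begin{equation}\label{eq:invis}
\theta\in E\quad\Longrightarrow\quad\theta^*\notin E.
\end{equation}
Fix such a $c$ which lies in the interior of the given neighborhood and has the property in Lemma \ref{lem:loop}.

For large $\lambda$, $s\in[0,\pi]$ and a real $a\in C_c^\infty(B)$, put
\[
p_s=p+\ep\,a(x)\cos\phi,\qquad \phi=\lambda x\cdot\xi+s,\qquad\ep=\lambda^{-k}.
\]
Let $\Lambda^s$ be the data for the speed $p_s^{-1/2}$. We claim that for every integer $M\geq1$ there are $a\neq0$ and $\kappa$ such that, for every integer $k\ge2$,
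\begin{equation}\label{eq:claim}
\|\Lambda^0-\Lambda^\pi\|\cleq\lambda^\kappa\ep^M\qquad\text{as }\lambda\to\infty.
\end{equation}
This proves the theorem. Indeed $\|p_0-p_\pi\|_{L^2}$ is comparable to $\ep$, and $p_s\to p$ in $C^{k-1}$, so it suffices to take $M>2/\alpha$ and then $k$ large. Below, $\kappa$ denotes various exponents which depend only on $M$, and \emph{negligible} means $O(\lambda^{-\infty})$.

Let $\|F\|_{L^2(O_T)}\le1$, and let $u$ solve \eqref{eq:ivp} for the speed $p_s^{-1/2}$. Its energy is bounded, uniformly in $t$ and $\lambda$. We split $u$ by a smooth partition of unity in the time frequency $\omega$. The part with $|\omega|\geq\ep^{-M}$ is $O(\ep^M)$ in $L^2(O_T)$. What remains is a part with $|\omega|\le2K\lambda$, and $O(\log\lambda)$ dyadic parts with
\[
h|\omega|\in[\tfrac12,2],\qquad K\lambda\le h^{-1}\cleq\ep^{-M}.
\]
Each part is negligible for $t\le-1$, with rapid decay as $t\to-\infty$. The first three subsections treat the dyadic parts and fix $K$, independently of $a$ and $k$. The last subsection treats the low frequencies and fixes $a$.

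\subsection{Reduction for the high frequencies}
By conjugation, it is enough to consider a dyadic part $u_h$ composed of waves $e^{-i\omega t}$ with $\omega>0$. Note that $\mu:=\lambda h\le1/K$, and that $O(h^\infty)$ is the same as negligible.

Let $\|G\|_{L^2(O_T)}\le1$, and let $v$ be the solution with source $G$, for the speed $p_s^{-1/2}$, which vanishes for $t>T$. Let $v_h$ be its localization to $h\omega\in[\frac14,4]$ by a cutoff equal to $1$ on $[\frac12,2]$. Then $U=u_h/h$ and $V=v_h/h$ are bounded in $L^\infty_tL^2_x$, and $V$ is negligible for $t\ge T+1$. With $P=-h^2p_s^{-1}\Delta$, differentiating \eqref{eq:ivp} in $s$ gives
\begin{equation}\label{eq:ds}
(\pa_su_h,G)_{L^2}=-\iint p_s\,(\pa_sP)U\,\overline V\,dx\,dt .
\end{equation}
We must show that this is $O(\lambda^\kappa\ep^M)$.

Define the compact set
\[
\Gamma=\{\eta\in\R^d:\ \eta/|\eta|\in E,\ \tfrac14\le c(x_0)|\eta|\le4\},
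\]
and let $\Gamma_\delta$ be its closed $\delta$-neighborhood. If $\theta\perp\xi$ then $\theta^*=-\theta$. So by \eqref{eq:invis} we may fix $\delta>0$ such that
\begin{equation}\label{eq:trans}
|\eta\cdot\xi|\ge\delta\qquad\text{for }\eta\in\Gamma_{4\delta}\cap(-\Gamma_{4\delta}).
\end{equation}
In words, no transmitted ray is tangent to the layers.

\subsection{Localization of the perturbed waves}
Let $\psi\in C_c^\infty(\R^d)$ be real, supported in $\Gamma_\delta$ and equal to $1$ on $\Gamma_{\delta/2}$. Let $\chi$ be equal to $1$ on an open ball $W$ about $x_0$ and have sufficiently small support. We assume from now on that $\supp a\subset W$. We claim that, if $K$ is large,
\begin{equation}\label{eq:loc}
(1-\psi(-hD_x))\chi U\ \text{ and }\ (1-\psi(hD_x))\chi V\quad\text{are }O((\ep\lambda)^M)
\end{equation}
in $L^2((-1,T+1);H^2_h)$, where $H_h^2$ is the semiclassical Sobolev space.

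We work in the semiclassical phase space of $\R^d\times\R$. Characteristic points and bicharacteristics are those of the unperturbed operator $h^2\Lc_c$. Let $\Sigma_0$ be the set of all points over $\Obar\times[0,T]$ with $h\omega\in[\frac14,4]$. Given $\Sigma_r$, let $\Sigma_r^+$ be its closed $1/K$-neighborhood in the variable $\eta$ dual to $x$. Let $\Sigma_{r+1}$ be the union of $\Sigma_r^+$ and the forward flow-out of its characteristic points.

We show by induction that $U=O((\ep\lambda)^r)$ microlocally outside $\Sigma_r$. This is clear for $r=0$. Let $z\notin\Sigma_{r+1}$. Away from $\Sigma_0$ we have, up to a negligible term,
\[
h^2\Lc_cU=-\ep a\cos\phi\,h^2U_{tt},
\]
and multiplication by $e^{\pm i\phi}$ shifts $\eta$ by $\pm\mu\xi$. If $z$ is not characteristic, the elliptic estimate and the induction hypothesis give $U=O(\ep(\ep\lambda)^r)$ near $z$. This includes the region where $|\eta|$ is large, where the estimate gains two derivatives.

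If $z$ is characteristic, its backward bicharacteristic avoids $\Sigma_r^+$. Solving transport equations, choose a semiclassical pseudodifferential operator $Q$ which is elliptic at $z$ and microsupported in a thin tube about this curve, and which commutes with $h^2p^{-1}\Lc_c$ up to a negligible error, from $t=-2$ until slightly after $z$. On that time interval, up to a negligible term,
\[
h^2p^{-1}(p_s\pa_t^2-\Delta)QU=\ep\,[p^{-1}a\cos\phi\,h^2\pa_t^2,\,Q]\,U .
\]
The commutator is $\lambda h$ times a sum of terms $e^{\pm i\phi}Q_\pm$, where $Q_\pm$ are uniformly bounded pseudodifferential operators microsupported outside $\Sigma_r$. So the right side is $O(h(\ep\lambda)^{r+1})$. The energy estimate for the \emph{perturbed} operator, which is uniform in $\lambda$, gives $h\pa_tQU=O((\ep\lambda)^{r+1})$. This completes the induction.

As $K\to\infty$, the part of $\Sigma_M$ over $\Bbar\times[-1,T+1]$ shrinks to the flow-out of the characteristic points of $\Sigma_0$. Over $x_0$ this flow-out has $-\eta\in\Gamma$. So for small $\supp\chi$ and large $K$ we obtain \eqref{eq:loc} for $U$. Reversing time gives it for $V$.

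\subsection{Averaging over the phase}
We now use the classical method of averaging to write $\pa_sP$ as a commutator, microlocally on the transmitted rays.

Let $\Ac_r$ be the class of operators
\[
\sum_{|j|\le r}e^{ij\phi}b_j(x,hD_x),
\]
where $b_j$ is independent of $s$, vanishes for $x\notin\supp a$, and $\lambda^{-\kappa}b_j$ is bounded in the Schwartz space. Expand
\[
P=\sum_{r<M}\ep^rP_r+O(\ep^M),\qquad P_r=-(-a\cos\phi)^r\,p^{-r-1}h^2\Delta .
\]
Write $\ad_XY=h^{-1}[X,Y]$. We have
\begin{equation}\label{eq:shift}
e^{-ij\phi}\,b(x,hD_x)\,e^{ij\phi}=b(x,hD_x+j\mu\xi),
\end{equation}
so each commutator gains a factor $\lambda h$. Thus, if $X\in\Ac_r$ and $Y\in\Ac_{r'}\cup\{P_{r'}\}$, then $\ad_XY\in\Ac_{r+r'}$.

We compute with formal power series in $\ep$ modulo $\ep^M$. We write $X\equiv Y$ if the symbols of all coefficients of $X-Y$ are negligible for $\eta$ in a neighborhood of $\Gamma_{2\delta}\cap(-\Gamma_{2\delta})$. By \eqref{eq:shift}, each bracket shrinks this neighborhood by $O(M/K)$. We start from $\Gamma_{3\delta}\cap(-\Gamma_{3\delta})$, and the number of brackets depends only on $M$, so this is harmless for large $K$.

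For $0<|j|<M$, \eqref{eq:shift} shows that $h^{-1}[e^{ij\phi}b(x,hD_x),P_0]$ is $e^{ij\phi}$ times the operator with symbol
\[
-\lambda j\,c^2\,(2\eta\cdot\xi+j\mu)\,b+\mathcal Tb .
\]
Here $\mathcal T$ is uniformly bounded on the Schwartz space and does not enlarge supports in $x$. For $K\geq M/\delta$, \eqref{eq:trans} gives $|2\eta\cdot\xi+j\mu|\ge\delta$ on $\Gamma_{4\delta}\cap(-\Gamma_{4\delta})$. Using a cutoff in $\eta$ and an asymptotic series in powers of $1/\lambda$, we can therefore choose $b$ so that this symbol takes prescribed values on $\Gamma_{3\delta}\cap(-\Gamma_{3\delta})$, up to a negligible error.

Let $X=\sum_{0<r<M}\ep^rX_r$. The coefficient of $\ep^r$ in $e^{\ad_X}P$ is $\ad_{X_r}P_0$ plus terms which involve only $X_1,\dots,X_{r-1}$. We choose $X_r\in\Ac_r$ successively to cancel all harmonics $e^{ij\phi}$ with $j\ne0$. Then
\[
0\equiv\pa_s(e^{\ad_X}P)=e^{\ad_X}\big(\pa_sP+\ad_ZP\big),\qquad Z=\int_0^1e^{-\sigma\ad_X}\pa_sX\,d\sigma .
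\]
Hence $\pa_sP+\ad_ZP\equiv0$. Truncating the series, we get an operator $Z=\sum_{0<r<M}\ep^rZ_r$, with $Z_r\in\Ac_r$, such that
\begin{equation}\label{eq:nf}
\pa_sP=-h^{-1}[Z,P]+R+O(\lambda^\kappa\ep^M),\qquad R\equiv0.
\end{equation}
Here $R$ has only the harmonics $|j|<M$. Every term has order at most two and has its range supported in $\supp a$.

Insert \eqref{eq:nf} in \eqref{eq:ds}. The operator $P$ is symmetric for the measure $p_s\,dx$, and $Z$ commutes with $\pa_t$. Both $U$ and $V$ are annihilated by $h^2\pa_t^2+P$ for $x\notin\Obar$, and $Z$ is negligible on functions supported in $\Obar$. So integration by parts shows that the commutator contributes a negligible amount.

In the term with $R$, we may use \eqref{eq:loc} to replace $U$ by $\psi(-hD_x)\chi U$ and $V$ by $\psi(hD_x)\chi V$, at a cost $O(\lambda^\kappa\ep^M)$. The resulting operator $\psi(hD_x)\,p_sR\,\psi(-hD_x)$ is negligible, by \eqref{eq:shift} and $R\equiv0$.

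So \eqref{eq:ds} is $O(\lambda^\kappa\ep^M)$. Integrating in $s$ and summing over $h$, we see that the dyadic parts obey \eqref{eq:claim}.

\subsection{The low frequencies}
Let $u^\flat$ be the part of $u$ with $|\omega|\le2K\lambda$. Let $u_\emptyset$ be the corresponding part of the unperturbed solution. For a sequence of signs $\sigma=(\sigma',\sigma_r)\in\{\pm1\}^r$, let $u_\sigma$ be the retarded solution of
\[
\Lc_cu_\sigma=-\tfrac12\,a\,e^{i\sigma_r\lambda x\cdot\xi}\,\pa_t^2u_{\sigma'},
\]
and put $j(\sigma)=\sum_i\sigma_i$. Each time derivative costs a factor $O(\lambda)$, so the energy estimate gives
\[
u^\flat=\sum_{r<M}\ep^r\sum_{\sigma\in\{\pm1\}^r}e^{ij(\sigma)s}u_\sigma+O(\lambda^\kappa\ep^M)\qquad\text{in }L^2(O_T).
\]
The functions $u_\sigma$ do not depend on $s$. It remains to show that $u_\sigma$ is negligible on $O_T$ if $j(\sigma)\ne0$.

We use the semiclassical wave front set with parameter $1/\lambda$, and we let $F$ depend arbitrarily on $\lambda$, so the conclusion is uniform in $F$. The variable $\tau=\omega/\lambda$ is conserved and bounded. By ellipticity, $u_\sigma$ has no wave front set at $\eta=\infty$ when $r\ge1$. Put $\tau_0=\frac14\min c$, and split once more into the ranges $|\tau|\le\tau_0$ and $\tau_0/2\le|\tau|\le2K$.

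In the first range, characteristic points have $|\eta|\le\frac14$. We claim that the wave front set of $u_\sigma$ over $B$ lies in $|\eta-j(\sigma)\xi|\le\frac14$. This holds for $u_\emptyset$, and by induction it holds for the source of $u_\sigma$. If $j(\sigma)=0$, the claim follows from ellipticity. If $j(\sigma)\neq0$, the source is microlocalized in the elliptic region, so an elliptic parametrix and the energy estimate show that $u_\sigma$ has the same wave front set as its source. This proves the claim. It also shows that, for $j(\sigma)\ne0$, the whole wave front set of $u_\sigma$ lies over $\supp a$.

In the second range we use propagation of singularities. A point in the wave front set of $u_\sigma$ over $\Obar\times[0,T]$ is the end of a broken bicharacteristic which starts over $\Obar\times[0,T]$. This curve has the jumps $\eta\mapsto\eta+\sigma_i\xi$, $i=1,\dots,r$, at points of $\supp a$. Consecutive jumps either occur at the same point of space-time, or are joined by a forward bicharacteristic segment.

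Suppose such curves, with $r<M$ and $j(\sigma)\neq0$, exist however small we take the support of $a$ about $x_0$. By compactness there is one with all its jumps at $x_0$. Merge simultaneous jumps and discard the trivial ones. At least one jump remains. Each remaining jump $\eta\mapsto\eta+j\xi$, $j\in\mathbb Z\setminus\{0\}$, joins two covectors of length $|\tau|/c(x_0)$. So it is a mirror reflection, with $\eta\cdot\xi=-j/2$ before it and $\eta\cdot\xi=j/2$ after it.

Two consecutive reflections would give a loop excluded by Lemma \ref{lem:loop}. A single reflection would give a direction with $\theta,\theta^*\in E$, contrary to \eqref{eq:invis}. So no such curve exists if $a$ is supported sufficiently close to $x_0$. This proves \eqref{eq:claim} and the theorem. \qed

\section{Proof of Proposition \ref{prop:key}}\label{sec:prop}

For each dominant pair we send a narrow beam along the incident ray and test the linearized wave along the reflected ray. Each meeting of the rays contributes one Fourier integral operator, and we compare these operators in $H^{-N}$. We take $c=c_0$ at first.

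\subsection{The source and the test waves}
Fix $(x_0,\xi_0)\in\Bbar\times S$ and a dominant pair for it, with rays $\gamma_1,\gamma_2$. Whenever $\gamma_1(-t)=\gamma_2(t)$, the directions $-\theta_1(-t)$ and $\theta_2(t)$ are different, since otherwise $\theta_2=-\theta_1$. So such times are isolated, and there are finitely many meeting times $t_0=0,t_1,\dots,t_I$. Put $x_i=\gamma_2(t_i)$.

Choose $\ell_1,\ell_2>0$ with $\gamma_1(\ell_1),\gamma_2(\ell_2)\in O$. Conjugate points along a ray are isolated, so we may assume that $\gamma_1(\ell_1)$ is not conjugate along $\gamma_1$ to any $\gamma_1(-t_i)$. Choose $\chi\in C_c^\infty(2B)$, equal to $1$ near $\Bbar$, so that the $t_i$ are the only times in $[-\ell_1,\ell_2]$ with $\gamma_1(-t)=\gamma_2(t)\in\supp\chi$.

Let $F$ be a point source at $(\gamma_1(\ell_1),-\ell_1)$; at the end we translate time so that it lies in $O_1$. We take its symbol to be elliptic at the two opposite null covectors which generate the ray $\gamma_1(-t)$, and rapidly decreasing outside a thin cone about them.

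Away from the source point, $u$ is a Lagrangian distribution \cite{DH}. It is singular only in a thin tube about this ray, and its principal symbol does not vanish on the ray. By the choice of $\ell_1$, near $(x_i,t_i)$ it is conormal to a smooth front $t=\phi_i(x)$, and the order of the singularity does not depend on $i$. The vector $\nu_i=c\nabla\phi_i$ has unit length, and $\nu_i(x_i)=-\theta_1(-t_i)$.

Next let $Ef$ solve $\Lc_cEf=0$ with the Cauchy data $(Q_0f,Q_1f)$ at $t=\ell_2$. Here $Q_0,Q_1$ are classical pseudodifferential operators with kernels compactly supported in $O\times O$. We take $Q_0$ elliptic at $(\gamma_2(\ell_2),\theta_2(\ell_2))$ and microsupported in a small conic neighborhood of this point, and $Q_1=-i|D|Q_0$ modulo a smoothing operator. Then $E$ is a Fourier integral operator, and $Ef$ is singular only in a thin tube about $\gamma_2$.

Let $\beta(t)$ be $1$ for $t\le\ell_2$ and vanish shortly afterwards. Put $v=\beta Ef$ and $G=\Lc_cv$. By the finite speed of propagation, $G$ is compactly supported in $O\times\R$. By \eqref{eq:pair},
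\begin{equation}\label{eq:R}
\la w_c(m,F),G\ra=\int m\,Rf\,dx,\qquad Rf:=\chi\int u_tv_t\,dt .
\end{equation}

\subsection{The structure of $R$}
Let $\chi_i$ be a cutoff with small support which equals $1$ near $(x_i,t_i)$. Make the two tubes so thin that, over $\supp\chi$, they intersect only in the interiors of the sets $\{\chi_i=1\}$. Elsewhere either $u$ is smooth or $E$ is smoothing. The singularities of the other factor have non-zero time frequency, so the integration in $t$ removes them. Hence, modulo a smoothing operator,
\[
R=\sum_{i=0}^IR_i,\qquad R_if=\chi\int\chi_i\,u_tv_t\,dt .
\]

We have $\chi_iu_t=\int e^{i\omega(\phi_i(x)-t)}b_i(x,\omega)\,d\omega$ with a classical symbol $b_i$. Therefore
\[
R_if(x)=2\pi\chi(x)\,\big(b_i(x,D_t)v_t\big)(x,\phi_i(x)).
\]
The time and space frequencies of $v$ are comparable, so $b_i(x,D_t)$ acts on it as a pseudodifferential operator.

Near $t=t_i$, the wave $v$ is obtained from $v(\cdot,t_i)$ by geometric optics, with a phase $\Psi(x,t,\eta)$ satisfying
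\[
\Psi_t=-c|\nabla_x\Psi|,\qquad \Psi|_{t=t_i}=x\cdot\eta .
\]
The restriction to the front has the phase $\Psi(x,\phi_i(x),\eta)$. At $x_i$, with $\eta$ in the direction $\theta_2(t_i)$, its mixed Hessian has the determinant $1-\nu_i\cdot\theta_2(t_i)\neq0$. So $R_i$ is a Fourier integral operator associated with the graph of a canonical transformation $\kappa_i$. All the $R_i$ have the same order, which we make zero by the choice of the order of $Q_0$.

Suppose the ray issued from a covector $(y,\zeta)$ at $t=\ell_2$ crosses the $i$-th front at $x$ in the direction $\theta$. Differentiating the phase gives
\[
\kappa_i(y,\zeta)=(x,\xi),\qquad c(x)\,\xi=|\zeta|\,(\theta-\nu_i(x)).
\]
In particular, $R_0R_0^*$ is a pseudodifferential operator whose principal symbol is non-negative, and positive at $(x_0,\theta_1+\theta_2)$.

Put $\varrho_i(y,\zeta)=c_0(x)|\xi|/|\zeta|$. On the central ray $\varrho_i=|\theta_1(-t_i)+\theta_2(t_i)|$. By \eqref{eq:dom}, if the microsupport of $Q_0$ is small enough, there are constants $0<a_1<a_0$ such that on this microsupport
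\begin{equation}\label{eq:gap}
\varrho_0>a_0,\qquad \varrho_i<a_1\quad\text{for }i\ge1.
\end{equation}

\subsection{The estimate}
There is an $s_0$ such that $\|G\|_{H^1}\cleq\|f\|_{s_0}$. So for $N\ge s_0$ and large $T$, \eqref{eq:R} gives
\[
\|R^*m\|_{-N}\cleq\|w_c(m,F)\|_{H^{-1}(O_T)}.
\]
Put $n=c_0^{-N}\la D\ra^{-N}m$. By Egorov's theorem,
\[
\la D\ra^{-N}R_i^*m=A_iR_i^*n+(\text{an operator of order }-1)\,n,
\]
where $A_i$ is a pseudodifferential operator whose principal symbol is $\varrho_i^N$ on the microsupport of $Q_0$. By \eqref{eq:gap} and G\aa rding's inequality, up to errors $C_N\|n\|_{-1}$ we have
\[
\|A_0R_0^*n\|_0\ge a_0^N\|R_0^*n\|_0,\qquad \|A_iR_i^*n\|_0\le a_1^N\|R_i^*n\|_0\quad\text{for }i\geq1.
\]
The $R_i$ are bounded on $L^2$. Hence, with $C_0$ independent of $N$,
\begin{equation}\label{eq:one}
\|R_0^*n\|_0\le C_0\Big(\frac{a_1}{a_0}\Big)^N\|n\|_0+C_N\big(\|w_c(m,F)\|_{H^{-1}(O_T)}+\|n\|_{-1}\big).
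\end{equation}
Since $n$ is real, \eqref{eq:one} also holds for the operator whose kernel is the complex conjugate of that of $R_0$. So we obtain ellipticity at both $(x_0,\xi_0)$ and $(x_0,-\xi_0)$.

By the compactness of $\Bbar\times S$, there are finitely many such operators $R_{0,j}$, with sources $F_j$, for which $\sum_jR_{0,j}R_{0,j}^*$ is elliptic over a neighborhood of $\Bbar$. Let $\widetilde\chi$ be supported in this neighborhood and equal to $1$ near $\Bbar$. Then, with $C_1$ independent of $N$,
\[
\|\widetilde\chi n\|_0\le C_1\Big(\sum_j\|R_{0,j}^*n\|_0+\|n\|_{-1}\Big).
\]
Since $m$ is supported in $\Bbar$, we also have $\|(1-\widetilde\chi)n\|_0\le C_N\|m\|_{-N-1}$. We add these two inequalities, use \eqref{eq:one}, and fix $N$ so large that the terms with $\|n\|_0$ on the right are absorbed. This proves the estimate for $c=c_0$.

For $c$ near $c_0$ we keep the sources, the cutoffs, the operators $Q_0,Q_1$ and the definition of $n$. The geometric facts we used are the absence of conjugate points at the meetings, the location of the intersections of the tubes, the non-vanishing of the Hessians, the inequalities \eqref{eq:gap}, and ellipticity. These are finitely many open conditions on compact sets of ray segments, so they persist.

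The phases and amplitudes solve ordinary differential equations along these segments, and so depend continuously on $c$. The remainders are controlled by energy estimates. Each bound above involves only finitely many derivatives of these quantities. Thus $C_0,C_1$ are uniform on a neighborhood of $c_0$ and, once $N$ is fixed, so is $C_N$ on a smaller neighborhood. \qed

\section{Construction of examples}\label{sec:ex}

\begin{proposition}
\begin{enumerate}
\item[(a)] If, for each $x\in\Bbar$, the directions escaping from $x$ have more than half the measure of $S$, then $c\in\Rc$.
\item[(b)] A radial speed belongs to $\Rc$ if and only if it satisfies \eqref{eq:herg}.
\item[(c)] Let $b\in C_c^\infty(-1,1)$ with $\max b'>2$, and let $c(x)=1+\delta\,b\big((|x|-\frac12)/\delta\big)$. For small $\delta>0$, the speed $c$ belongs to $\Dc$ and has an open set of trapped rays.
\end{enumerate}
\end{proposition}

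\begin{proof}
\underline{Proof of (a).} The map $\theta\mapsto\theta^*$ preserves measure. So $\theta$ and $\theta^*$ both escape for a set of $\theta$ of positive measure, and some such $\theta$ has $\theta\cdot\xi\neq0$.

\noindent\underline{Proof of (b).} All directions escape from the origin. Let $|x|=r>0$ and $e=x/r$, and let $\alpha\in[0,\pi/2]$ be the angle between $\theta$ and the line $\R e$. With $\rho(r)=r/c(r)$, the quantity $\rho\sin\alpha$ is constant along rays. Define $\alpha_r\in(0,\pi/2]$ by
\[
\rho(r)\sin\alpha_r=\min_{r'\ge r}\rho(r').
\]

If $\alpha<\alpha_r$, an outward direction escapes. So does an inward one, unless $\rho(r)\sin\alpha$ is a critical value of $\rho$, and by Sard's theorem this excludes only a null set. If $\alpha_r<\pi/2$ and $\alpha\geq\alpha_r$, the ray cannot cross the sphere on which the minimum is attained. So, when $\alpha_r<\pi/2$, the escaping directions form a subset of full measure in the two open caps of radius $\alpha_r$ about $\pm e$. When $\alpha_r=\pi/2$, almost all directions escape.

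The map $\theta\mapsto\theta^*$ takes these caps to the caps about $\pm e^*$. The angle between the lines $\R e$ and $\R e^*$ is at most $\pi/2$, with equality when $\xi\cdot e=1/\sqrt2$. Hence every $(x,\xi)$ has a reflecting pair exactly when $\alpha_r>\pi/4$. This holds for all $r$ if and only if \eqref{eq:herg} holds.

\noindent\underline{Proof of (c).} For small $\delta$, the derivative $\rho'=(c-rc')/c^2$ is negative somewhere. So $\alpha_r<\pi/2$ on an interval of radii, and an open set of rays is trapped.

If one of $\pm\xi$ escapes from $x$, there is a dominant pair by Section \ref{sec:gen}. Otherwise, since $\rho(r)=r+O(\delta)$, we have $|x|=\frac12+O(\delta)$ and $\xi\cdot e=O(\sqrt\delta)$. Let $e'$ be the unit vector orthogonal to $\xi$ which is closest to $e$, and take
\[
\theta_1=\frac{\xi+e'}{\sqrt2},\qquad\theta_2=\frac{\xi-e'}{\sqrt2}.
\]

By the conservation of $\rho\sin\alpha$, each of the two complete rays crosses the layer $||x|-\frac12|\le\delta$ at most twice, at an angle close to $\pi/4$, and its direction changes by $O(\delta)$. So both directions escape, and
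\[
\gamma_{x,\theta_2}(t)-\gamma_{x,\theta_1}(-t)=t\,\big(\sqrt2\,\xi+O(\delta)\big).
\]
Hence the only meeting time is $0$, and the pair is dominant.
\end{proof}

\end{document}
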